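\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmq}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title{A classification theorem for symplectic Hilbert manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider strong symplectic forms on manifolds modelled on the separable infinite-dimensional Hilbert space. We prove that the homotopy type and the cohomology class of the form are their only invariants: every homotopy equivalence which respects the classes is homotopic to a symplectomorphism, and every class occurs. In particular open balls, open cylinders and the whole space are all symplectomorphic. We also prove that every diffeomorphism which respects the classes is a uniform limit of symplectomorphisms, and that a uniformly small change of the Hamiltonian makes any Hamiltonian flow, for instance the BBM flow on $H^{1/2}_0(\T)$, follow any prescribed isotopy.
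\end{abstract}

\maketitle

\section{Introduction}

In 1985 M. Gromov \cite{gromov} discovered that a ball of $\R^{2n}$ has no symplectic embedding into a thinner cylinder. Many wave equations are Hamiltonian systems on a Hilbert space, and some of them obey the same restriction. An example is the Benjamin--Bona--Mahony (BBM) equation
$$u_t+u_x+uu_x-u_{txx}=0$$
on $H^{1/2}_0(\T)$, for which D. Roum\'egoux \cite{rou} deduced it from the conservation of a symplectic capacity. One is led to ask which symplectic invariants belong to the infinite-dimensional phase space itself, and not to a particular class of equations. There are no local ones, by Weinstein's version of the Darboux theorem \cite{weinstein}. In this article we determine all the global ones.

Let $Z$ be a separable real Hilbert space of infinite dimension. A \emph{Hilbert manifold} is a connected, separable, metrizable $C^\infty$ manifold without boundary modelled on $Z$. A \emph{symplectic form} on it is a smooth closed $2$-form $\omega$ such that $\xi\mapsto\omega(\xi,\cdot)$ is an isomorphism from each tangent space onto its dual. We write $[\omega]$ for its real cohomology class. A \emph{symplectomorphism} is a $C^\infty$ diffeomorphism, in particular a bijection, which preserves the forms. Our main result is

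\begin{thm}\label{thm:main}
Let $(M,\omega)$ and $(M',\omega')$ be symplectic Hilbert manifolds. A continuous map $g:M\to M'$ is homotopic to a symplectomorphism if and only if it is a homotopy equivalence and $g^*[\omega']=[\omega]$. Moreover, on any Hilbert manifold, every real cohomology class of degree $2$ contains a symplectic form.
\end{thm}

No completeness, convexity or boundedness is assumed. Give $Z$ the form $\langle J\cdot,\cdot\rangle$, where $J$ is an orthogonal complex structure, and let $(p_j,q_j)_{j\ge1}$ be orthonormal Darboux coordinates. Write
$$B_r=\{x\in Z:\|x\|<r\},\qquad \mathcal C_R=\{x\in Z: p_1^2+q_1^2<R^2\}.$$

\begin{cor}\label{cor:main}
\begin{enumerate}
\item Every contractible symplectic Hilbert manifold is symplectomorphic to $Z$. This applies to $B_r$ and $\mathcal C_R$ for all $r,R>0$.
\item Two connected open subsets of $Z$ are symplectomorphic if and only if they are homotopy equivalent.
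\item A symplectic Hilbert manifold is symplectomorphic to an open subset of $Z$ if and only if its form is exact.
\end{enumerate}
\end{cor}

The symplectomorphisms can be found close to given maps. An \emph{isotopy} of $M$ is a smooth map $(t,x)\mapsto\Psi_t(x)$ from $[0,1]\times M$ to $M$ such that $\Psi_0$ is the identity and each $\Psi_t$ is a diffeomorphism. In the next two statements $\dist$ is any distance defining the topology, and $\eps:M\to(0,\infty)$ is any continuous function.

\begin{thm}\label{thm:dense}
Let $g:(M,\omega)\to(M',\omega')$ be a diffeomorphism between symplectic Hilbert manifolds such that $g^*[\omega']=[\omega]$. There is an isotopy $\Theta_t$ of $M$ such that $g\circ\Theta_1$ is a symplectomorphism and
$$\dist\big(g(\Theta_t(x)),g(x)\big)<\eps(x)\qquad\text{for all }t,x.$$
\end{thm}

\begin{thm}\label{thm:flow}
Let $(M,\omega)$ be a symplectic Hilbert manifold, $H$ a smooth function on $[0,1]\times M$ and $\Psi_t$ any isotopy of $M$. There is a smooth function $F$ on $[0,1]\times M$ such that the Hamiltonian $H+F$ generates an isotopy $\Phi^F_t$, and
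$$|F(t,x)|<\eps(x),\qquad \dist\big(\Phi^F_t(x),\Psi_t(x)\big)<\eps(x)\qquad\text{for all }t,x.$$
\end{thm}

In finite dimension the opposite holds: by the theorem of Eliashberg and Gromov, a diffeomorphism which is a locally uniform limit of symplectomorphisms is symplectic (see \cite{HZ}). We also prove a version for families (Theorem \ref{thm:families}). It shows for instance that smoothly isotopic symplectomorphisms are symplectically isotopic.

The search for symplectic rigidity in infinite dimension goes back to S. Kuksin \cite{kuksin}, who constructed a capacity preserved by flows which are compact perturbations of linear ones. This is the capacity used in \cite{rou}. Non-squeezing was obtained by finite-dimensional approximation for the cubic Schr\"odinger equation \cite{bourgain,KVZ} and for the KdV equation \cite{CKSTT,ntekoume}. For abstract maps it was proved by Abbondandolo and Majer \cite{AM} when the image of the ball is convex and some derivatives are bounded, and by Sukhov and Tumanov \cite{ST} under regularity assumptions in a Hilbert scale.

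The closest work to ours is the recent note of Abbondandolo \cite{hotel}, which shows that non-squeezing is false in general. It constructs a symplectomorphism of $Z$ onto some open subset of $\mathcal C_R$, and a symplectomorphism of $Z$ onto itself which sends a ball into a thinner cylinder. These examples rule out one invariant. They do not decide whether a ball is symplectomorphic to a cylinder, whether $Z$ carries exotic symplectic forms, or whether the Eliashberg--Gromov theorem survives. Theorem \ref{thm:main} is the symplectic counterpart of the classification of smooth Hilbert manifolds by Burghelea--Kuiper, Moulis and Eells--Elworthy \cite{BK,moulis,EE}, which we use.

Our proof follows Moser's method \cite{moser}. The main difficulty is that Moser's vector field need not be complete. In section \ref{sec:conf} we show that \emph{every} vector field becomes complete, with arbitrarily small orbits, after adding a suitable Hamiltonian vector field. That section is elementary and self-contained. In section \ref{sec:manifolds} we join any two cohomologous symplectic forms by a path, adapting Gromov's $h$-principle for open manifolds, and we prove the results above. In section \ref{sec:BBM} we return to the BBM equation.

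\section{Hamiltonian flows in Hilbert spaces and a confinement theorem}\label{sec:conf}

\subsection{The setting and an abstract confinement theorem}

In this section $M$ is an open subset of $Z$ and $(\omega_t)_{0\le t\le1}$ is a smooth family of symplectic forms on $M$. Write $\omega_t(x)(\xi,\xi')=\langle\Omega(t,x)\xi,\xi'\rangle$ and $P=-\Omega^{-1}$. The map $P$ is smooth for the operator norm. The Hamiltonian vector field of a function $F$ on $[0,1]\times M$ is
$$X_F=P\nabla F,\qquad\text{so that}\qquad\omega_t(X_F,\cdot)=-dF.$$
Here $\nabla$ and $d$ act on the space variable only.

\begin{thm}\label{thm:conf}
Let $Y:[0,1]\times M\to Z$ be smooth and let $\eps:M\to(0,\infty)$ be continuous. There is a smooth function $F$ on $[0,1]\times M$, with $|F(t,x)|<\eps(x)$, such that every maximal solution of
\begin{equation}\label{eq:ode}
\dot x=Y(t,x)+X_F(t,x)
\end{equation}
is defined on $[0,1]$ and satisfies $\|x(t)-x(t')\|<\eps(x(t'))$ for all $t,t'$. In particular the flow of \eqref{eq:ode} is an isotopy of $M$.
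\end{thm}

\begin{rmq}
This is false in $\R^{2n}$. If $Y(x)=-x$, the flow of \eqref{eq:ode} contracts volumes by a fixed factor whatever $F$ is, so it cannot stay uniformly close to the identity.
\end{rmq}

We fix a smooth function $\psi:\R\to[0,1]$ which equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$.

\subsection{A bounded Hamiltonian whose flow is almost a translation}

In infinite dimension the loop $e^{iq}I$ is contractible in the unitary group. This is a special case of Kuiper's theorem \cite{kuiper}, and we record an explicit contraction.

\begin{lem}\label{lem:loop}
Let $V$ be a separable complex Hilbert space of infinite dimension. There is a family $U(a,q)$ of unitary operators of $V$, smooth in $(a,q)\in\R^2$ for the operator norm and $2\pi$-periodic in $q$, such that
$$U(0,q)=I,\qquad U(1,q)=e^{iq}I,\qquad\|\partial_qU\|\le4.$$
\end{lem}

\begin{proof}
Write $I=\Pi_1+\Pi_2+\Pi_3$ with mutually orthogonal projections of infinite rank. Both $\Pi_j$ and $I-\Pi_j$ have infinite rank, so they are conjugate by a unitary operator. By the spectral theorem this operator is $e^{iT_j}$ with $T_j$ bounded and self-adjoint. The projections $\Pi_j(a)=e^{iaT_j}\Pi_je^{-iaT_j}$ then join $\Pi_j$ to $I-\Pi_j$. Set
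$$U(a,q)=e^{-iq}\,e^{iq\Pi_1(a)}\,e^{iq\Pi_2(a)}\,e^{iq\Pi_3(a)}.$$
Each of the four factors is $2\pi$-periodic and has $q$-derivative of norm $1$. For $a=0$ and for $a=1$ the three projections commute, and their sum is $I$ and $2I$ respectively.
\end{proof}

\begin{prop}\label{prop:model}
Let $\omega_*$ be a constant symplectic form on $Z$, let $v\in Z$ and $\delta>0$. There are a two-dimensional subspace $E\subset Z$ and a smooth function $f:\R\times Z\to\R$ with the following properties.
\begin{enumerate}
\item $f(s,\cdot)=0$ for $s\notin(0,1)$, and $f$, $\nabla f$, $D\nabla f$ are bounded on $\R\times Z$.
\item The time-one map $\phi$ of the Hamiltonian flow of $f$ for $\omega_*$ satisfies
$$\|\phi(x)-x-v\|\le\delta\qquad\text{whenever }\dist(x,E)\ge1.$$
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: the Hamiltonian.} We first work on $\C\oplus L^2([0,1];V)$. Its points are written $x=(q+ip,z)$. We denote by $\langle\cdot,\cdot\rangle$ the real part of a Hermitian product, and we use the form $\langle i\cdot,\cdot\rangle$, for which $X_f=i\nabla f$. Let
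$$r_z(y)=\int_0^y|z(y')|^2\,dy',\qquad 0\le y\le1.$$
This function of $y$ is continuous and nondecreasing. For a large number $m$ put
$$G(s,q,r)=U\big(\psi(s)\psi(m+1-r),q\big),\qquad S=-i(\partial_sG)G^{-1}.$$
The operator $S(s,q,r)$ is self-adjoint and has bounded derivatives of all orders. It vanishes if $s\notin(0,1)$ or $r\ge m+1$. Define
$$f_m(s,x)=\frac12\int_0^1\big\langle S(s,q,r_z(y))z(y),z(y)\big\rangle\,dy.$$
The map $z\mapsto r_z$ is continuous and quadratic with values in $C([0,1])$, and composition with $S$ is a smooth operation on continuous functions. Hence $f_m$ is smooth.

Let $[0,y_*]$ be the interval where $r_z\le m+1$. The derivatives of $f_m$ at $x$ are obtained by differentiating under the integral sign, and the integrands vanish for $y>y_*$. For $y\le y_*$ we have
$$|Dr_z[\zeta](y)|\le2\sqrt{m+1}\,\|\zeta\|,\qquad |D^2r_z[\zeta,\zeta'](y)|\le2\|\zeta\|\|\zeta'\|,$$
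and $\|z\|_{L^2([0,y_*])}\le\sqrt{m+1}$. So $f_m$, $\nabla f_m$ and $D\nabla f_m$ are bounded on the whole space. In particular the flow of $f_m$ is global.

\emph{Step 2: the flow.} By Fubini's theorem, Hamilton's equations are
$$\dot q=0,\qquad\dot p=\frac12\int_0^1\langle\partial_qS\,z,z\rangle\,dy,\qquad
\dot z(y)=iSz(y)+i\Big(\int_y^1\langle\partial_rS\,z,z\rangle\,dy'\Big)z(y),$$
where $S$ and its derivatives are evaluated at $(s,q,r_z(\cdot))$. Fix the initial value $(q+ip,z)$, and evaluate $G$ at $(s,q,r_z(\cdot))$ as well. We claim that the last component of the solution is
$$z_s(y)=e^{i\vartheta_s(y)}Gz(y),\qquad
\vartheta_s(y)=\int_0^s\!\!\int_y^1\langle\partial_rS\,Gz,Gz\rangle\,dy'\,ds'.$$
Indeed $z_0=z$. Since $|z_s(y)|=|z(y)|$ we have $r_{z_s}=r_z$. Finally $\partial_sG=iSG$, and the scalar factor $e^{i\vartheta_s}$ does not change $\langle\partial_rS\,z_s,z_s\rangle$. The claim follows.

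For $y>y_*$ we have $G=I$ and $\vartheta_s=0$. Therefore
\begin{equation}\label{eq:dz}
\|z_1-z\|\le2\sqrt{m+1}.
\end{equation}
Differentiating $\partial_sG=iSG$ in $q$ gives $\partial_s(G^{-1}\partial_qG)=iG^{-1}(\partial_qS)G$. As $G=I$ for $s=0$, the equation for $p$ integrates to
$$p(1)-p(0)=\frac12\int_0^1\big\langle-i(G^{-1}\partial_qG)(1,q,r_z(y))\,z(y),z(y)\big\rangle\,dy.$$
The operator in this integral equals $I$ where $r_z\le m$, vanishes where $r_z\ge m+1$, and always has norm at most $4$. Suppose that $\|z\|^2\ge m$. Since $r_z$ is continuous, the integral of $|z|^2$ over $\{r_z\le m\}$ is exactly $m$, and its integral over $\{m<r_z<m+1\}$ is at most $1$. Thus $|p(1)-p(0)-m/2|\le2$. With \eqref{eq:dz} and $e=(i,0)$, the time-one map $\phi_m$ satisfies
$$\Big\|\phi_m(x)-x-\frac m2e\Big\|\le2+2\sqrt{m+1}\qquad\text{if }\|z\|\ge\sqrt m.$$

\emph{Step 3: normalization.} Let $\lambda=2/m$. The Hamiltonian $\lambda^2f_m(s,x/\lambda)$ has time-one map $\phi(x)=\lambda\phi_m(x/\lambda)$, and
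$$\|\phi(x)-x-e\|\le\frac{4(1+\sqrt{m+1})}m\qquad\text{if }\|z\|\ge\frac2{\sqrt m}.$$
We come back to $(Z,\omega_*)$. If $v=0$ we take $f=0$. Otherwise recall that, by polar decomposition, $\omega_*$ is the form $\langle i\cdot,\cdot\rangle$ of a complex Hilbert structure on $Z$ with an equivalent norm (see \cite{AM}). So there is a linear symplectic isomorphism from $Z$ onto $\C\oplus L^2([0,1];V)$ which sends $v$ to $ce$ for some $c>0$. Composing it with $(q,p)\mapsto(cq,p/c)$ we may assume $c=1$. We pull back the plane $\C\oplus\{0\}$ and the rescaled Hamiltonian by this isomorphism. The isomorphism does not depend on $m$, so (2) holds for $m$ large.
\end{proof}

\begin{rmq}
Contractible loops of unitary maps were used to squeeze contact domains by Eliashberg, Kim and Polterovich \cite{EKP}. Quadratic Hamiltonians switched on and off by conserved tail norms are the building blocks of \cite{hotel}, where one also has to stay away from a linear subspace. Cutting a function at the point where its accumulated mass reaches a given level is a known device for constructing Lipschitz retractions of a ball onto its boundary (see \cite{GK}). Here it ensures that every point far from $E$ contains a piece of mass exactly $m$, so that all these points drift by nearly the same amount.
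\end{rmq}

\subsection{An averaging lemma}

We now use many small and fast copies of this flow to imitate a vector field $\chi(t,x)v$, where $\chi$ is a cut-off function. The imitation has to persist in the presence of other vector fields. In the hypothesis \eqref{eq:hyp} below, $L$ accounts for the bounded ones, and $\rho$ for those which may be very large but have small integrals in time.

\begin{lem}\label{lem:av}
Let $(t_*,x_*)\in[0,1]\times M$, $v\in Z$ and $0<\delta\le1$. There is a neighbourhood $\OO$ of $(t_*,x_*)$ in $[0,1]\times M$ with the following property. Let $\chi:[0,1]\times Z\to[0,1]$ be a smooth Lipschitz function with support in $\OO$, and let $L,\eta>0$. Then there are a smooth function $F$ on $[0,1]\times M$ and a number $\rho>0$ such that:
\begin{enumerate}
\item $\supp F\subset\supp\chi$, $|F|\le\eta$, and $X_F$ is bounded;
\item if $\mathcal I\subset[0,1]$ is an interval and $x:\mathcal I\to M$ is a $C^1$ path with
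\begin{equation}\label{eq:hyp}
\Big\|\int_a^b\big(\dot x(t)-X_F(t,x(t))\big)\,dt\Big\|\le L(b-a)+\rho
\end{equation}
for all $a<b$ in $\mathcal I$, then for all $a<b$ in $\mathcal I$
\begin{equation}\label{eq:concl}
\Big\|\int_a^b(X_F-\chi v)(t,x(t))\,dt\Big\|\le\delta\int_a^b\chi(t,x(t))\,dt+\eta.
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
Apply Proposition \ref{prop:model} to the constant form $\omega_{t_*}(x_*)$, the vector $v$ and the number $\delta/2$. This gives $E$, $f$ and $\phi$. Let $P_*=P(t_*,x_*)$, let $K\ge1$ be a bound for $|f|$ and $\|\nabla f\|$, and let $\Lambda$ be a Lipschitz constant for all the maps $P_*\nabla f(s,\cdot)$. Choose $w\in Z$ with $\dist(x_*-w,E)=2$. We take $\OO$ so small that
\begin{equation}\label{eq:O}
\dist(x-w,E)\ge1,\qquad\|P(t,x)-P_*\|\le\frac{\delta e^{-\Lambda}}{4K}\qquad\text{on }\OO.
\end{equation}

Let $\chi$, $L$, $\eta$ be given. Put $A=K(\|P_*\|+1)+1$ and fix an integer $n$ with
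\begin{equation}\label{eq:n}
\frac{3A+2\|v\|}n\le\frac\eta2.
\end{equation}
Let $h\in(0,1)$ be small. The conditions imposed on $h$ below involve only the constants already chosen and the Lipschitz constant of $\chi$. For $k\ge0$ let $t_k=kh^2$, and let $j_k\in\{0,\dots,n-1\}$ be the residue of $k$ modulo $n$. We set $\rho=h^3$ and
\begin{equation}\label{eq:F}
F(t,x)=h\sum_{k\ge0}\psi\big(n\chi(t,x)-j_k\big)\,f\Big(\frac{t-t_k}{h^3},\frac{x-w}{h^2}\Big).
\end{equation}
The $k$-th term vanishes unless $t_k<t<t_k+h^3$, and these intervals are disjoint. On the $k$-th one,
$$X_F=h^{-1}\psi(n\chi-j_k)\,P\nabla f+hn\,\psi'(n\chi-j_k)\,f\,P\nabla\chi,$$
with $f$ and $\nabla f$ evaluated as in \eqref{eq:F}. For $h$ small we get $|F|\le Kh\le\eta$ and $\|X_F\|\le A/h$. This proves (1). It also shows that along any path
\begin{equation}\label{eq:crude}
\int_{[t_k,t_{k+1}]\cap\mathcal I}\|X_F\|\,dt\le Ah^2.
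\end{equation}
Now let $x$ satisfy \eqref{eq:hyp}. In the rest of the proof, $X_F$, $P$ and $\chi$ are evaluated along $(t,x(t))$.

\emph{Step 1: one interval.} Suppose that $[t_k,t_{k+1}]\subset\mathcal I$ and that $n\chi\ge j_k+1$ on this interval. We claim that
\begin{equation}\label{eq:kick}
\Big\|\int_{t_k}^{t_{k+1}}X_F\,dt-h^2v\Big\|\le\delta h^2.
\end{equation}
On this interval $(t,x(t))\in\OO$ and $X_F=h^{-1}P\nabla f$. Put
$$\xi(s)=h^{-2}\big(x(t_k+h^3s)-w\big),\qquad0\le s\le1.$$
Then \eqref{eq:hyp} gives
\begin{equation}\label{eq:xi}
\Big\|\xi(s)-\xi(0)-\int_0^sP\nabla f(s',\xi(s'))\,ds'\Big\|\le(L+1)h.
\end{equation}
By \eqref{eq:O}, replacing $P$ by $P_*$ adds at most $\delta e^{-\Lambda}/4$ to the right-hand side. Gronwall's inequality then yields
$$\|\xi(1)-\phi(\xi(0))\|\le e^\Lambda(L+1)h+\delta/4.$$
Moreover $\dist(\xi(0),E)\ge h^{-2}\ge1$, so $\|\phi(\xi(0))-\xi(0)-v\|\le\delta/2$. For $s=1$ the integral in \eqref{eq:xi} equals $h^{-2}\int_{t_k}^{t_{k+1}}X_F\,dt$. It therefore differs from $v$ by at most $(1+e^\Lambda)(L+1)h+3\delta/4$, which proves \eqref{eq:kick} for $h$ small.

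\emph{Step 2: one block.} We call \emph{blocks} the intervals $\Delta=[t_{ln},t_{(l+1)n}]$, $l\ge0$. They have length $|\Delta|=nh^2$. Let $\Delta\subset\mathcal I$ be a block. By \eqref{eq:hyp} and \eqref{eq:crude}, the diameter of $x(\Delta)$ is at most $(A+L)nh^2+h^3$. Let $c\in[0,n]$ be the mean value of $n\chi$ on $\Delta$. Since $\chi$ is Lipschitz, for $h$ small we have
$$|n\chi-c|\le1\ \text{ on }\Delta,\qquad\int_\Delta\chi\,dt=ch^2.$$
The block consists of $n$ intervals $[t_k,t_{k+1}]$, one for each value of $j_k$.
\begin{itemize}
\item If $j_k\le c-2$, then \eqref{eq:kick} holds. The number $\ell$ of these intervals satisfies $c-2\le\ell\le c$.
\item If $j_k\ge c+1$, then $X_F=0$ along the path.
\item At most three intervals remain, and for them we use \eqref{eq:crude}.
\end{itemize}
Adding up and using \eqref{eq:n}, we find
$$\Big\|\int_\Delta(X_F-\chi v)\,dt\Big\|\le\ell\delta h^2+(c-\ell)\|v\|h^2+3Ah^2\le\delta\int_\Delta\chi\,dt+\frac\eta2|\Delta|.$$

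\emph{Step 3: conclusion.} An interval $[a,b]\subset\mathcal I$ is a union of blocks and of at most two parts of blocks. By \eqref{eq:crude} these parts contribute at most $2(A+\|v\|)nh^2$, which is less than $\eta/2$ for $h$ small. Since $b-a\le1$, this proves \eqref{eq:concl}.
\end{proof}

\subsection{Proof of the confinement theorem}

We superpose countably many Hamiltonians given by Lemma \ref{lem:av}, each one chosen after the previous ones.

\subsubsection{Construction of the Hamiltonian}

Extend $\min(\eps,1)$ by $0$ outside $M$, call this function $\eps_1$, and replace $\eps(x)$ by $\inf_{x'\in Z}(\eps_1(x')+\|x-x'\|)$. The new function is still positive on $M$ and is not larger than the old one. So we may assume that $\eps$ is $1$-Lipschitz and that
$$\eps(x)\le\min\big(1,\dist(x,Z\setminus M)\big).$$

At each point $(t_*,x_*)$ apply Lemma \ref{lem:av} with $v=-Y(t_*,x_*)$ and $\delta=\eps(x_*)/16$. Shrink $\OO$ so that $\|Y+v\|\le\delta\le\eps/8$ on $\OO$. Choose a radial bump function $\beta:[0,1]\times Z\to[0,1]$, supported in $\OO$ and equal to $1$ on an open ball centred at $(t_*,x_*)$. It is smooth and Lipschitz. Countably many of these balls cover $[0,1]\times M$. We denote the corresponding data by $\OO_j,v_j,\delta_j,\beta_j$, $j\ge1$, and we set
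$$\chi_j=\beta_j\prod_{k<j}(1-\beta_k).$$
Each $\chi_j$ is smooth, Lipschitz and supported in $\OO_j$. On the $k$-th ball all $\chi_j$ with $j>k$ vanish, so $(\chi_j)$ is a locally finite partition of unity on $[0,1]\times M$. The vector field
$$W=Y+\sum_j\chi_jv_j=\sum_j\chi_j(Y+v_j)$$
satisfies
\begin{equation}\label{eq:W}
\|W\|\le\sum_j\delta_j\chi_j\le\eps/8\le1.
\end{equation}

We define $F_j$ and $\rho_j$ by induction on $j$, applying Lemma \ref{lem:av} to $\chi_j$ with
$$L_j=1+\sum_{k\le j}\|v_k\|+\sum_{k<j}\sup\|X_{F_k}\|,\qquad
\eta_j=2^{-j}\min(\delta_j,\rho_1,\dots,\rho_{j-1}).$$
Note that
\begin{equation}\label{eq:tail}
\sum_{k>j}\eta_k\le\min(\rho_j,2^{-j}).
\end{equation}
The sum $F=\sum_jF_j$ is locally finite, hence smooth. Since $F_j$ is supported in $\OO_j$, where $\eta_j\le2^{-j}\eps/8$, we have $|F|\le\eps/8$.

\subsubsection{A priori estimates}

Let $x$ be a solution of \eqref{eq:ode} on a compact interval $\mathcal I$. All functions below are evaluated along $(t,x(t))$. We claim that for every $j$
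\begin{equation}\label{eq:claim}
\Big\|\int_a^b(X_{F_j}-\chi_jv_j)\,dt\Big\|\le\delta_j\int_a^b\chi_j\,dt+\eta_j\qquad\text{for all }a<b\text{ in }\mathcal I.
\end{equation}
The graph of $x$ is compact, so it meets only finitely many of the sets $\supp\chi_j$. Thus the left-hand side is zero for $j$ large, and we can argue by \emph{descending} induction. Assume \eqref{eq:claim} for all indices $k>j$. The equation can be written
$$\dot x-X_{F_j}=W-\sum_{k\le j}\chi_kv_k+\sum_{k<j}X_{F_k}+\sum_{k>j}(X_{F_k}-\chi_kv_k).$$
By \eqref{eq:W} we have $\|W\|+\sum_{k>j}\delta_k\chi_k\le1$. Hence
\begin{equation}\label{eq:modulus}
\Big\|\int_a^b(\dot x-X_{F_j})\,dt\Big\|\le L_j(b-a)+\sum_{k>j}\eta_k.
\end{equation}
By \eqref{eq:tail} this is the hypothesis \eqref{eq:hyp} for $F_j$, and Lemma \ref{lem:av} gives \eqref{eq:claim} for the index $j$. So \eqref{eq:claim} and \eqref{eq:modulus} hold for all $j$.

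Let $\bar\eps=\max_{t\in\mathcal I}\eps(x(t))$. We integrate
$$\dot x=W+\sum_j(X_{F_j}-\chi_jv_j).$$
Only the indices $j$ for which $\OO_j$ meets the graph of $x$ contribute, and for them $\eta_j\le2^{-j}\bar\eps/8$. By \eqref{eq:W} and \eqref{eq:claim} we get $\|x(t)-x(t')\|\le3\bar\eps/8$ for all $t,t'\in\mathcal I$. As $\eps$ is $1$-Lipschitz, it follows that $\bar\eps\le\eps(x(t'))+3\bar\eps/8$. Therefore
\begin{equation}\label{eq:small}
\|x(t)-x(t')\|\le\tfrac35\,\eps(x(t')).
\end{equation}

\subsubsection{Global existence}

In infinite dimension a bounded solution may still fail to converge at the end of its interval of existence, so \eqref{eq:small} is not enough. Let $x$ be a maximal solution. By \eqref{eq:modulus} and \eqref{eq:tail}, for every $j$ and all $a<b$ in its domain,
$$\|x(b)-x(a)\|\le\big(L_j+\sup\|X_{F_j}\|\big)(b-a)+2^{-j}.$$
Hence $x$ is uniformly continuous, and it has a limit in $Z$ at both ends of its domain. These limits belong to $M$, by \eqref{eq:small} and because $\eps\le\dist(\cdot,Z\setminus M)$. By local existence and maximality, the domain is $[0,1]$. This holds for solutions starting at any time, so the flow maps are diffeomorphisms of $M$. Theorem \ref{thm:conf} is proved. \qed

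\section{Application to symplectic Hilbert manifolds}\label{sec:manifolds}

\subsection{Results from differential topology}

Hilbert manifolds admit smooth partitions of unity, and Cartan's formula and the Poincar\'e lemma hold on them \cite{lang}. In particular their de Rham cohomology is their real singular cohomology. We use two classical theorems.

\begin{description}
\item[(T1)] (Kuiper \cite{kuiper}) The orthogonal group of $Z$, and the unitary group of a separable complex Hilbert space of infinite dimension, are contractible for the norm topology.
\item[(T2)] (Burghelea--Kuiper, Moulis, Eells--Elworthy \cite{BK,moulis,EE}) Every Hilbert manifold is diffeomorphic to an open subset of $Z$. Every homotopy equivalence between Hilbert manifolds is homotopic to a diffeomorphism.
\end{description}

By (T2), every Hilbert manifold is also diffeomorphic to $N\times Z$ for some open set $N\subset Z$.

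The constant symplectic forms on $Z\oplus Z$ make up an open subset $\mathcal S$ of the Banach space of bounded skew-symmetric forms. By polar decomposition, $\mathcal S$ retracts by deformation onto the space of orthogonal complex structures. The latter is the base of a fibre bundle whose total space is the orthogonal group and whose fibre is the unitary group. By (T1) all homotopy groups of $\mathcal S$ vanish. Being open in a Banach space, $\mathcal S$ is then an absolute retract \cite{palais}: a continuous map from a closed subset of a metric space to $\mathcal S$ extends to the whole space.

\begin{rmq}\label{rmq:local}
Consider a condition on a point $x$ of a Hilbert manifold and a number $\epsilon>0$ which remains true when $\epsilon$ decreases. Suppose that near each point it holds with some constant $\epsilon$. Then there is a smooth positive function $\epsilon$ such that it holds for all pairs $(x,\epsilon(x))$. It suffices to average the local constants with a partition of unity.
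\end{rmq}

\subsection{Paths of symplectic forms}

\begin{prop}\label{prop:path}
Let $\omega_0$ and $\omega_1$ be cohomologous symplectic forms on a Hilbert manifold $M$. They are joined by a smooth family of symplectic forms $\omega_t$ such that $\partial_t\omega_t=d\alpha_t$ for a smooth family of $1$-forms $\alpha_t$.
\end{prop}

We follow the scheme of Gromov's $h$-principle for open manifolds, in the form given by Eliashberg and Mishachev \cite{EM}. One solves the problem near a rapidly oscillating submanifold, and then compresses the manifold into a neighbourhood of it. Our submanifold is the graph of the following map.

\begin{lem}\label{lem:Q}
Let $N\subset Z$ be open and let $\epsilon:N\to(0,\infty)$ be continuous. There are smooth maps $Q:N\to Z$ and $R:N\to\mathcal L(Z)$ such that
$$R(x)\,DQ(x)=I,\qquad\|Q(x)\|\le\epsilon(x),\qquad\|R(x)\|\le\epsilon(x).$$
\end{lem}

\begin{proof}
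We use the classical coherent state map with values in the separable Hilbert space $\mathcal F=\bigoplus_{k\ge0}Z^{\otimes k}$,
$$\Gamma(x)=e^{-\|x\|^2/2}\Big(\frac{x^{\otimes k}}{\sqrt{k!}}\Big)_{k\ge0}.$$
The power series has infinite radius of convergence, so $\Gamma$ is smooth. We have $\langle\Gamma(x),\Gamma(x')\rangle=e^{-\|x-x'\|^2/2}$. This identity and its derivatives at $x=x'$ give
$$\|\Gamma(x)\|=1,\qquad\langle D\Gamma(x)\xi,\Gamma(x)\rangle=0,\qquad\|D\Gamma(x)\xi\|=\|\xi\|.$$
Choose a locally finite smooth partition of unity $(\chi_j)_{j\ge1}$ on $N$, and numbers $\epsilon_j>0$ with $\epsilon_j\le\epsilon$ on $\supp\chi_j$. Identify $Z$ isometrically with the sum of countably many copies of $\mathcal F$, and set
$$Q(x)=\big(\epsilon_j\chi_j(x)\,\Gamma(2^j\epsilon_j^{-2}x)\big)_{j\ge1}.$$
Then $Q$ is smooth and $\|Q\|\le\sum_j\epsilon_j\chi_j\le\epsilon$. For each $x$ there is an index $j$ with $\chi_j(x)\ge2^{-j}$. The two terms in the derivative of the $j$-th component are orthogonal, so
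$$\|DQ(x)\xi\|\ge2^j\epsilon_j^{-1}\chi_j(x)\|\xi\|\ge\|\xi\|/\epsilon(x).$$
We take $R=(DQ^*DQ)^{-1}DQ^*$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:path}]
We may assume that $M=N\times Z$ with $N$ open in $Z$. We write its points $(x,y)$, and we let $\omega_1=\omega_0+d\lambda$.

\emph{Step 1: a path of nondegenerate forms.} There is a smooth map $(t,x)\mapsto\nu_t(x)$ from $[0,1]\times N$ to $\mathcal S$ with $\nu_0(x)=\omega_0(x,0)$ and $\nu_1(x)=\omega_1(x,0)$. To see this, prescribe the first value for $t\le1/3$ and the second for $t\ge2/3$, and extend continuously, using that $\mathcal S$ is an absolute retract. Since $\mathcal S$ is open, the extension can be smoothed with a partition of unity without changing it near $t=0$ and $t=1$. Put
$$b_t(x)=\nu_t(x)-(1-t)\omega_0(x,0)-t\omega_1(x,0),$$
so that $b_0=b_1=0$.

\emph{Step 2: closed forms which are nondegenerate near a graph.} Let $Q$ and $R$ be given by Lemma \ref{lem:Q}, for a function $\epsilon$ to be chosen. Define $\Xi:M\to Z\oplus Z$ and $1$-forms $\mu_t$ on $M$ by
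$$\Xi(x,y)=\big(R(x)(Q(x)-y),\,y\big),\qquad\mu_t(x,y)=\tfrac12\,b_t(x)\big(\Xi(x,y),\cdot\big).$$
The closed forms
$$\sigma_t=\omega_0+d(t\lambda+\mu_t)=(1-t)\omega_0+t\omega_1+d\mu_t$$
join $\omega_0$ to $\omega_1$. At a point $(x,Q(x))$ we have
$$\Xi=(0,Q(x)),\qquad D\Xi(\xi,\zeta)=(\xi-R(x)\zeta,\zeta),$$
so $\|\Xi\|\le\epsilon(x)$ and $\|D\Xi-I\|\le\epsilon(x)$. Now
\begin{multline*}
2\,d\mu_t(w,w')=b_t(D\Xi\,w,w')+b_t(w,D\Xi\,w')\\
+(Db_t\,w)(\Xi,w')-(Db_t\,w')(\Xi,w).
\end{multline*}
It follows that
\begin{multline*}
\|\sigma_t(x,Q(x))-\nu_t(x)\|\le\epsilon(x)\big(\|b_t(x)\|+\|Db_t(x)\|\big)\\
+\max_{j=0,1}\ \sup_{\|y\|\le\epsilon(x)}\|\omega_j(x,y)-\omega_j(x,0)\|.
\end{multline*}
By compactness of $[0,1]$, each point of $N$ has a neighbourhood on which, uniformly in $t$, the norms of $b_t$ and $Db_t$ are bounded and $\nu_t$ stays at a positive distance from the complement of $\mathcal S$. By continuity of $\omega_0,\omega_1$ and Remark \ref{rmq:local}, we can therefore choose $\epsilon$ so that $\sigma_t(x,Q(x))\in\mathcal S$ for all $t$ and $x$. Using compactness and Remark \ref{rmq:local} once more, we find a smooth function $a>0$ on $N$ such that all the forms $\sigma_t$ are symplectic on
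$$\mathcal U=\{(x,y):\|y-Q(x)\|<a(x)\}.$$

\emph{Step 3: compression.} For $0\le u\le1$ define $\gamma_u:M\to M$ by
$$\gamma_u(x,y)=\Big(x,\ uQ(x)+\frac y{\sqrt{1+u\|y\|^2/a(x)^2}}\Big).$$
The differential of $\gamma_u$ is triangular with invertible diagonal blocks, $\gamma_0$ is the identity, and $\gamma_1(M)\subset\mathcal U$. Hence
\begin{equation}\label{eq:three}
u\mapsto\gamma_u^*\omega_0,\qquad t\mapsto\gamma_1^*\sigma_t,\qquad u\mapsto\gamma_{1-u}^*\omega_1
\end{equation}
are three consecutive paths of symplectic forms on $M$, leading from $\omega_0$ to $\omega_1$. Their derivatives have smooth primitives, since
$$\partial_u\gamma_u^*\omega_j=d\big(\omega_j(\partial_u\gamma_u,D\gamma_u\,\cdot)\big),\qquad
\partial_t\gamma_1^*\sigma_t=d\gamma_1^*(\lambda+\partial_t\mu_t).$$
We reparametrize each path so that it is constant near its ends, and we concatenate them.
\end{proof}

\subsection{Proofs of the main results}

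\begin{proof}[Proof of Theorem \ref{thm:dense}]
By (T2) we may assume that $M$ is open in $Z$. By Remark \ref{rmq:local} there is a positive continuous function $\eps'$ such that $\dist(g(x'),g(x))<\eps(x)$ whenever $x'\in M$ and $\|x'-x\|<\eps'(x)$. Apply Proposition \ref{prop:path} to $\omega_0=\omega$ and $\omega_1=g^*\omega'$, and define $Y$ by $\omega_t(Y,\cdot)=-\alpha_t$. Let $F$ be given by Theorem \ref{thm:conf} for $Y$ and $\eps'$, and let $\Theta_t$ be the isotopy generated by $Y+X_F$. By Cartan's formula,
$$\partial_t(\Theta_t^*\omega_t)=\Theta_t^*\big(d\alpha_t+d(-\alpha_t-dF)\big)=0.$$
Thus $(g\circ\Theta_1)^*\omega'=\Theta_1^*\omega_1=\omega$. The estimate follows from $\|\Theta_t(x)-x\|<\eps'(x)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The conditions on $g$ are clearly necessary. If they hold, then by (T2) the map $g$ is homotopic to a diffeomorphism, which still pulls $[\omega']$ back to $[\omega]$. By Theorem \ref{thm:dense} this diffeomorphism is isotopic to a symplectomorphism.

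For the last assertion write the manifold as $N\times Z$ with $N$ open in $Z$. Every class of degree $2$ is represented by the pull-back of a closed form $\langle\Sigma(x)\cdot,\cdot\rangle$ on $N$. Add to it the exact form $\langle\xi,\zeta'\rangle-\langle\zeta,\xi'\rangle$. The sum is represented by the operator $(\xi,\zeta)\mapsto(\Sigma(x)\xi-\zeta,\xi)$, which is invertible.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
In (1) and (2) the classes of the forms are zero, so Theorem \ref{thm:main} applies to any homotopy equivalence. In (3), exactness is clearly necessary. If the form is exact, we apply Theorem \ref{thm:main} to a diffeomorphism onto an open subset of $Z$, given by (T2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flow}]
We again assume that $M$ is open in $Z$. By compactness of $[0,1]$ and Remark \ref{rmq:local}, there is a positive continuous function $\eps'$ such that, for all $t$, we have $\eps'(x)\le\eps(\Psi_t(x))$ and
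$$x'\in M,\ \|x'-x\|<\eps'(x)\quad\Longrightarrow\quad\dist(\Psi_t(x'),\Psi_t(x))<\eps(x).$$
Let $X_H$ be the Hamiltonian vector field of $H$ for $\omega$. We apply Theorem \ref{thm:conf} with $\eps'$ and
$$\omega_t=\Psi_t^*\omega,\qquad Y(t,x)=D\Psi_t(x)^{-1}\big(X_H(t,\Psi_t(x))-\partial_t\Psi_t(x)\big).$$
It gives a function $\widetilde F$ and an isotopy $\Theta_t$. Set $F(t,x)=\widetilde F(t,\Psi_t^{-1}(x))$. The map $\Psi_t$ sends the Hamiltonian vector field of $\widetilde F$ for $\omega_t$ to that of $F$ for $\omega$. By the chain rule, $\Phi^F_t=\Psi_t\circ\Theta_t$ is the flow of $H+F$. Both estimates follow from the choice of $\eps'$.
\end{proof}

\begin{rmq}
These theorems give no bound on derivatives and no regularity up to a boundary, and in general there is none. A symplectomorphism from $B_1$ onto $Z$ is not Lipschitz. A symplectomorphism from $B_1$ onto $B_2$ does not extend to a diffeomorphism of the closed balls, because the closed characteristics of the two spheres have actions $\pi$ and $4\pi$.
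\end{rmq}

\subsection{Families of symplectomorphisms}

Let $\DD$ be the closed unit ball of $\R^d$. The next theorem says that, on the level of smooth families, symplectomorphisms have the same homotopy groups as the diffeomorphisms which respect the classes.

\begin{thm}\label{thm:families}
Let $g_\kappa:(M,\omega)\to(M',\omega')$, $\kappa\in\DD$, be a smooth family of diffeomorphisms between symplectic Hilbert manifolds, with $g_\kappa^*[\omega']=[\omega]$. Assume that $g_\kappa$ is symplectic for $\kappa$ near $\partial\DD$. There is a smooth family of isotopies $\Theta_{\kappa,t}$ of $M$, equal to the identity for $\kappa$ near $\partial\DD$, such that $g_\kappa\circ\Theta_{\kappa,1}$ is a symplectomorphism for every $\kappa$.
\end{thm}

\begin{proof}
We go through the proof of Theorem \ref{thm:dense} with $\omega_0=\omega$ and $\omega_1=g_\kappa^*\omega'$.

\emph{The path of forms.} Let $C$ be a closed collar of $\partial\DD$ such that $g_\kappa$ is symplectic for $\kappa$ in a neighbourhood of $C$. Let $\theta:\DD\to[0,1]$ be smooth, equal to $0$ near $\partial\DD$ and to $1$ outside $C$. Cartan's formula along the radii of $\DD$ gives a smooth family $\lambda_\kappa$ with $g_\kappa^*\omega'=\omega+d\lambda_\kappa$. Since $d\lambda_\kappa=0$ for $\kappa\in C$, we may replace $\lambda_\kappa$ by $\theta(\kappa)\lambda_\kappa$.

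In Step 1 of the proof of Proposition \ref{prop:path} we extend over $\DD\times[0,1]\times N$, prescribing also $\nu_t(x)=\omega(x,0)$ for $\kappa$ near $C$. Then $b_t=0$ and $\sigma_t=\omega$ for $\kappa\in C$. In Step 2 we choose $\epsilon$, $Q$, $R$ and $a$ independent of $\kappa$, by compactness of $\DD\times[0,1]$. In \eqref{eq:three} we replace each $\gamma_u$ by $\gamma_{\theta(\kappa)u}$. The forms remain symplectic, because either $\theta(\kappa)=1$ or $\sigma_t=\omega$. The resulting $\omega_t$, $\alpha_t$ and $Y$ are smooth in $\kappa$, and $\alpha_t$ vanishes where $\theta(\kappa)=0$. So there is $\tau>0$ such that $Y=0$ when $\dist(\kappa,\partial\DD)\le2\tau$.

\emph{The Hamiltonian.} In Lemma \ref{lem:av} we let $P$ and $\chi$ depend on $\kappa$, and we take for $\OO$ a neighbourhood of a point $(\kappa_*,t_*,x_*)$ on which \eqref{eq:O} holds. The numbers $n$, $h$ and $\rho$ are then the same for all $\kappa$, and \eqref{eq:F} is smooth in $\kappa$. In the proof of Theorem \ref{thm:conf} we cover $\DD\times[0,1]\times M$, using sets $\OO_j$ of diameter less than $\tau$. When $v_j=0$ we take $F_j=0$ and $\rho_j=1$, which trivially satisfy the conclusions of the lemma. The estimates apply without change to each fixed $\kappa$. The function $F$ is smooth in all variables and vanishes when $\dist(\kappa,\partial\DD)<\tau$. The flows of $Y+X_F$ are the required isotopies.
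\end{proof}

\section{Application to the BBM equation}\label{sec:BBM}

Let $Z=H^{1/2}_0(\T)$ be the space of real functions of class $H^{1/2}$ with mean zero, and put
$$\langle u,v\rangle=\int_\T\big(|\partial_x|^{-1}(1-\partial_x^2)u\big)\,v\,dx,\qquad J=-\partial_x|\partial_x|^{-1},\qquad\omega=\langle J\cdot,\cdot\rangle.$$
The function $H(u)=\int_\T(u^2/2+u^3/6)\,dx$ is smooth on $Z$, and the BBM equation is $\dot u=J\nabla H(u)$. By \cite{rou} its flow $\Phi_t$ is global and smooth, is bounded on bounded sets for bounded times, and never sends $B_r$ into a cylinder of smaller radius. The last property is destroyed by uniformly small perturbations of the Hamiltonian, which can imitate a damping of any strength.

\begin{cor}\label{cor:BBM}
Let $T,\gamma,\eps>0$. There is a smooth function $F$ on $[0,T]\times Z$, with $|F|<\eps$, such that the Hamiltonian equation
$$u_t+u_x+uu_x-u_{txx}=(1-\partial_x^2)J\nabla F(t,u)$$
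defines a smooth flow $\Phi^F_t$, $0\le t\le T$, of symplectomorphisms of $Z$, and
$$\|\Phi^F_t(u_0)-e^{-\gamma t}\Phi_t(u_0)\|<\eps\qquad\text{for all }u_0\in Z,\ 0\le t\le T.$$
In particular $\Phi^F_t$ is bounded on bounded sets, and for any given $r$ we have $\Phi^F_T(B_r)\subset B_{2\eps}$ if $\gamma$ is large enough.
\end{cor}

\begin{proof}
After rescaling time, apply Theorem \ref{thm:flow} to $H$ and to the isotopy $\Psi_t=e^{-\gamma t}\Phi_t$. The last assertions hold because $\bigcup_{0\le t\le T}\Phi_t(B_r)$ is bounded.
\end{proof}

The function $F$ is a nonlocal functional of $u$, and we make no claim about perturbations by differential operators. The perturbed flow keeps the smoothness and the boundedness used in \cite{rou}, but its nonlinear part cannot have the compactness property used there.

\end{document}
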